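\documentclass[11pt]{article}
\usepackage[a4paper,margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[unicode,hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}

\title{A short proof of the Erd\H{o}s--Gallai cycle decomposition conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kim and, independently, OpenAI recently showed that $O(n)$ cycles and single edges suffice to partition the edge set of any graph on $n$ vertices, as Erd\H{o}s and Gallai had conjectured. We give a short elementary proof. It is an induction with two cases: a sparse graph is split along a small separator, and in a dense graph one set of vertices is contracted to a single vertex. The proof uses no expanders and no earlier theorem on decompositions into paths or cycles.
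\end{abstract}

\section{Introduction}\label{sec:intro}

How many parts does it take to partition the edge set of a graph $G$, if each part must be a cycle or a single edge? Let $f(G)$ denote the least possible number. A tree on $n$ vertices requires $n-1$ parts, and a conjecture from the 1960s, recorded in~\cite{egp}, says that no graph is worse by more than a constant factor.

\begin{conjecture}[Erd\H{o}s and Gallai]\label{conj:eg}
Graphs $G$ on $n$ vertices satisfy $f(G)=O(n)$.
\end{conjecture}

Two relaxations were settled long ago. If paths are allowed as parts, then $n/2$ parts suffice by a theorem of Lov\'asz~\cite{lovasz}, and if the parts may share edges, then $n-1$ suffice by a theorem of Pyber~\cite{pyber}. Conlon, Fox and Sudakov~\cite{cfs} verified the conjecture when $G$ is random or has linear minimum degree, and sharper bounds for these classes followed in~\cite{kks,ggko}.

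For arbitrary graphs, the classical bound $O(n\log n)$ was lowered to $O(n\log\log n)$ in~\cite{cfs}, and then to $O(n\log^*n)$ by Buci\'c and Montgomery~\cite{bm}. In 2026, Kim~\cite{kim} and OpenAI~\cite{oai} independently proved Conjecture~\ref{conj:eg}. Our purpose is to give a simpler proof of their theorem.

\begin{theorem}[Kim~\cite{kim}, OpenAI~\cite{oai}]\label{thm:eg}
There is an absolute constant $C$ such that $f(G)\leq Cn$ for every graph $G$ on $n$ vertices.
\end{theorem}

\subsection{Previous proofs and our approach}

Both earlier proofs work with expanders, and both have to select a suitable scale among many. Kim removes cycles which decrease a potential function of the degrees. In what remains, he selects a window of degrees and finds an almost isolated subgraph of polynomial minimum degree, which he decomposes with the help of results from~\cite{bm} and~\cite{cfs}. The proof of OpenAI builds layers of expanding pieces at the scales $n^{0.95^j}$, selects one layer which pays for the preceding ones, and identifies pairs of vertices in it. It relies on Lov\'asz's theorem and on the hypergraph matching theorem of Aharoni and Haxell.

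Our induction step involves only the scale $n$, and it asks only whether $G$ has at least $n^{1.996}$ edges. If not, a standard separator argument applies.

\begin{lemma}\label{lem:sparse}
Let $n$ be sufficiently large, and let $G$ have $n$ vertices and fewer than $n^{1.996}$ edges. Then $G$ is the edge-disjoint union of at most $n^{0.998}$ cycles and two subgraphs whose orders $n_1,n_2$ satisfy
$$n_1,n_2\leq 3n/4\qquad\text{and}\qquad n\leq n_1+n_2\leq n+n^{0.998}.$$
\end{lemma}

In the other case, we get rid of some vertices at a constant cost per vertex. This is the main step.

\begin{theorem}\label{thm:dense}
There is a constant $K$ with the following property. If $n$ is sufficiently large and $G$ has $n$ vertices and at least $n^{1.996}$ edges, then some graph $G'$ satisfies
\begin{equation}\label{eq:reduce}
1\leq\lvert G'\rvert<n\qquad\text{and}\qquad f(G)\leq f(G')+K\big(n-\lvert G'\rvert\big).
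\end{equation}
\end{theorem}

To prove it, we find a single well-connected set $W$ \emph{whose vertices have degree $O(\lvert W\rvert)$ in the whole graph}. The set may be much smaller than $n$, and most edges at $W$ may leave it. Still, the degree bound lets us spend only $O(\lvert W\rvert)$ cycles on the edges at $W$ before we contract nearly all of $W$ to one vertex.

Several of our ideas come from earlier work. Closing paths greedily through a sparse random reservoir, whose unused edges are cheap to decompose, is due to Conlon, Fox and Sudakov~\cite{cfs}. Splitting the vertices into three random classes for this purpose is from~\cite{bm}. Induction with a slightly strengthened bound, and lifting the cycles of a quotient graph through reserved edges, appear in~\cite{oai}. Kim~\cite{kim} obtains separators from depth-first search and pays for cycles by eliminated vertices. He also pairs up the edges from a vertex into an expander, and treats the expander as one vertex when handling the unpaired edges~\cite[Section~6.3]{kim}. Our choice of $W$ is a variant of dependent random choice (see~\cite{fs}), and Lemma~\ref{lem:forests} adapts the labeling modulo a prime from Alon's work on linear arboricity (see~\cite[Chapter~5]{as}, and also~\cite{ffj}).

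Section~\ref{sec:outline} contains the induction and a sketch of the dense case. Section~\ref{sec:prelim} proves Lemma~\ref{lem:sparse} and a lemma on linear forests. The set $W$ is constructed in Section~\ref{sec:set}, and Theorem~\ref{thm:dense} is proved in Section~\ref{sec:dense}.

\subsection{Notation}

Graphs have no loops or parallel edges unless we call them multigraphs. A graph $G$ has $\lvert G\rvert\geq1$ vertices and $e(G)$ edges, and $N(v)$ and $d(v)$ denote the neighborhood and the degree of $v$. A path always has at least one edge, so it has two distinct \emph{ends}. A \emph{linear forest} is a union of vertex-disjoint paths. Constants in $O(\cdot)$ are absolute unless stated otherwise.

Besides Bertrand's postulate, we quote three textbook results. K\"onig's theorem~\cite{konig} states that the edges of a bipartite multigraph of maximum degree at most $r$ can be partitioned into $r$ matchings. The K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{kst} states that, for fixed $s$, a $K_{s,s}$-free graph on $n$ vertices has $O(n^{2-1/s})$ edges. Hoeffding's inequality~\cite{hoeffding} gives, for a binomial random variable $\xi$ with at most $n$ trials,
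\begin{equation}\label{eq:hoeffding}
\Pr\big[\lvert\xi-\mathbb{E}\xi\rvert>n^{0.51}\big]\leq 2\exp(-2n^{0.02}).
\end{equation}
So with probability $1-o(1)$, any $O(n^2)$ given variables of this kind are all within $n^{0.51}$ of their means.

\section{Proof of \texorpdfstring{Theorem~\ref{thm:eg}}{Theorem 1.1} and outline}\label{sec:outline}

\subsection{The induction}

We will need the induction twice, so we carry it out for a class of graphs.

\begin{lemma}\label{lem:induction}
Let $\mathcal{G}$ be a class of graphs closed under taking subgraphs, and let $K$ be a constant. Suppose that for all large $n$ and every $G\in\mathcal{G}$ with $n$ vertices and at least $n^{1.996}$ edges, some $G'\in\mathcal{G}$ satisfies~\eqref{eq:reduce}. Then there is a constant $C$ such that $f(G)\leq C\lvert G\rvert$ for all $G\in\mathcal{G}$.
\end{lemma}

\begin{proof}
Let $g(x)=x-x^{0.999}$. Then $g(1)=0$, and $g'(x)\geq 1/1000$ for $x\geq1$. Fix a large $n_0$, and then put $C=1000\max\{K,n_0^2\}$. We show by induction on $n=\lvert G\rvert$ that $f(G)\leq Cg(n)$. For $n<n_0$, this follows from $f(G)\leq\binom n2$, so let $n\geq n_0$.

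If $e(G)\geq n^{1.996}$, then~\eqref{eq:reduce} and the bound on $g'$ give
$$f(G)\leq Cg(\lvert G'\rvert)+K(n-\lvert G'\rvert)\leq Cg(n).$$
Otherwise we apply Lemma~\ref{lem:sparse}. With $\ell=n^{0.998}$, we have
$$n_1^{0.999}+n_2^{0.999}\geq\frac{n_1+n_2}{(3n/4)^{0.001}}\geq(4/3)^{0.001}\,n^{0.999}\geq n^{0.999}+2\ell,$$
as $n_0$ is large. Since $n_1+n_2\leq n+\ell$, it follows that $g(n_1)+g(n_2)\leq g(n)-\ell$. Therefore $f(G)\leq\ell+Cg(n_1)+Cg(n_2)\leq Cg(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eg}]
By Theorem~\ref{thm:dense}, the class of all graphs satisfies the hypothesis of Lemma~\ref{lem:induction}.
\end{proof}

The other application does not depend on Theorem~\ref{thm:dense}, and we will use it in the proof of that theorem. It can also be deduced from~\cite[Corollary~4.3]{cfs}.

\begin{corollary}\label{cor:free}
There is a constant $C_0$ such that $f(G)\leq C_0\lvert G\rvert$ for every $K_{201,201}$-free graph $G$.
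\end{corollary}

\begin{proof}
We have $2-1/201<1.996$. So by the K\H{o}v\'ari--S\'os--Tur\'an theorem, the hypothesis of Lemma~\ref{lem:induction} holds vacuously for this class.
\end{proof}

\subsection{Outline of the proof of \texorpdfstring{Theorem~\ref{thm:dense}}{Theorem 1.3}}

We find a set $W$ of $m\geq n^{0.99}$ vertices, each of degree at most $8m$, and a $K_{201,201}$-free subgraph $R$ on $W$, the \emph{reservoir}, in which any two vertices are joined by many short paths. A linear forest with all ends in $W$ can be closed into one cycle by such paths, as long as it leaves enough of $W$ untouched and no vertex is used as an end too often. We then take four steps.
\begin{enumerate}[label=\upshape(\arabic*)]
\item \emph{Long paths.} The edges at $W$ form a graph of maximum degree $O(m)$. We cover nearly all of those outside $R$ by $O(m)$ linear forests with few ends. Afterwards, apart from the reservoir, the vertices of a set $U\subseteq W$ of size $(1-o(1))m$ have small degree.
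\item \emph{Short paths.} Another $O(m)$ linear forests take up the remaining edges inside $U$, and all but at most one of the remaining edges from each other vertex to $U$.
\item \emph{Contraction.} Identifying the vertices of $U$ now gives a simple graph $G'$. Each cycle of $G'$ comes from a cycle of $G$ or from a path which meets $U$ only in its ends.
\item \emph{Closing up.} We close all these forests and paths through $R$. By Corollary~\ref{cor:free}, the rest of $R$ costs $O(m)$ parts.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

We first dispose of the sparse case.

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Let $\ell=n^{0.998}$. Delete the edges of cycles longer than $\ell$, one cycle at a time, until the remaining spanning subgraph $H$ has no such cycle. At most $e(G)/\ell\leq\ell$ cycles are deleted.

We claim that there is a set $S$ of at most $\ell$ vertices such that all components of $H-S$ have at most $n/2$ vertices. Take a depth-first search forest of $H$, so that every edge of $H$ joins a vertex to one of its ancestors. If no tree has more than $n/2$ vertices, take $S=\varnothing$. Otherwise, let $u$ be a deepest vertex whose subtree has more than $n/2$ vertices, and let $S$ consist of $u$ and its ancestors within distance $\ell-1$ in the tree. An edge from a proper descendant of $u$ to an ancestor of $u$ outside $S$ would close a cycle longer than $\ell$. So each component of $H-S$ lies in the subtree of a child of $u$ or avoids the subtree of $u$, and the claim follows.

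Put components of $H-S$ into a set $A$, largest first, until $\lvert A\rvert\geq n/3$ or none is left. Let $B$ be the union of the others. Then $\lvert A\rvert,\lvert B\rvert\leq 2n/3$, and the subgraphs $H[A\cup S]$ and $H[B\cup S]-E(H[S])$ are as required.
\end{proof}

In the next lemma, it is important that the number of forests is governed by $\Delta$, which may be much smaller than $n$.

\begin{lemma}\label{lem:forests}
Let $n$ be sufficiently large, and let $H$ be a graph on at most $n$ vertices with maximum degree at most $\Delta$. Then $H$ contains at most $\Delta/2+n^{0.76}$ edge-disjoint linear forests which have $O(n^{1.76})$ paths in total and cover all but $O(n^{1.76})$ edges of $H$.
\end{lemma}

\begin{proof}
Take a prime $p$ with $n^{1/4}\leq p\leq 2n^{1/4}$, and give the vertices independent uniform labels in $\mathbb{Z}_p$. By~\eqref{eq:hoeffding}, we can fix a labeling in which the number of neighbors of each vertex $v$ with each given label is within $n^{0.51}$ of $d(v)/p$. We discard the $O(n^{1.75})$ edges whose ends have equal labels.

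For $1\leq j\leq(p-1)/2$, form a digraph $H_j$ which has an arc from $u$ to $v$ whenever $uv\in E(H)$ and the label of $v$ minus the label of $u$ equals $j$. Each remaining edge becomes an arc of exactly one $H_j$, and all directed cycles of $H_j$ have length divisible by $p$. The out- and indegrees in $H_j$ satisfy
$$d^+(v),\,d^-(v)\leq r:=\lfloor\Delta/p+n^{0.51}\rfloor\qquad\text{and}\qquad\lvert d^+(v)-d^-(v)\rvert\leq 2n^{0.51}.$$

Fix $j$. Form a bipartite multigraph with two vertices $v^+,v^-$ for each vertex $v$, an edge $u^+v^-$ for each arc $uv$ of $H_j$, and $r-\max\{d^+(v),d^-(v)\}$ dummy edges $v^+v^-$ for each $v$. K\"onig's theorem partitions its edges into $r$ matchings. The arcs in one matching form vertex-disjoint directed paths and cycles. If $v$ is an end of one of these paths, then the matching misses $v^+$ or $v^-$. The degrees of $v^+$ and $v^-$ add up to $2r-\lvert d^+(v)-d^-(v)\rvert$, so this happens for at most $2n^{0.51}$ of the matchings.

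Over all $j$, we obtain at most $pr/2\leq\Delta/2+n^{0.76}$ systems of vertex-disjoint paths and cycles. Together they have at most $pn^{1.51}=O(n^{1.76})$ paths and at most $n^2/p\leq n^{1.75}$ cycles. We finish by discarding one edge of each cycle.
\end{proof}

\section{A well-connected set in a dense graph}\label{sec:set}

Throughout this section and the next, $n$ is sufficiently large, and $G$ has $n$ vertices and at least $n^{1.996}$ edges. We set
$$k=\lceil n^{0.99}\rceil,\qquad h=\lceil n^{0.96}\rceil\qquad\text{and}\qquad D=\lfloor n^{0.92}\rfloor,$$
so that $e(G)\geq 12\sqrt{kn^3}$, $nD\leq h^2$ and $2D\leq h$.

\subsection{Choosing the set}

We look for $W$ among the vertices which precede a suitable vertex $v$ in the order of degrees. Then $d(v)$ bounds all degrees in $W$, while $\lvert W\rvert$ will be at least a constant fraction of $d(v)$.

\begin{lemma}\label{lem:set}
There are sets $X\subseteq W\subseteq V(G)$ with the following properties, where $x,z\in X$ are called \emph{close} if $\lvert N(x)\cap N(z)\cap W\rvert\geq k/5$.
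\begin{enumerate}[label=\upshape(W\arabic*)]
\item\label{w:deg} $\lvert W\rvert\geq k$, and every vertex of $W$ has degree at most $8\lvert W\rvert$ in $G$.
\item\label{w:in} Every vertex of $W\setminus X$ has at least $k$ neighbors in $X$.
\item\label{w:close} For all $x,x'\in X$, at least $k/5$ vertices of $X$ are close to both $x$ and $x'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the vertices by nondecreasing degree. Let $B_v$ be the set of vertices before $v$, let $A_v=N(v)\cap B_v$, and let $b_v$ be the number of pairs $(x,z)\in A_v\times A_v$ with $\lvert N(x)\cap N(z)\cap B_v\rvert<k$. A pair $(x,z)$ is counted by $b_v$ only if $v$ is among the first $k$ vertices of $N(x)\cap N(z)$. Hence $\sum_vb_v\leq kn^2$, and the Cauchy--Schwarz inequality gives
$$\sum_v\Big(\frac{d(v)}4+4\sqrt{b_v+kn}\Big)\leq\frac{e(G)}2+4\sqrt{2kn^3}\leq e(G)=\sum_v\lvert A_v\rvert.$$
So we can fix a vertex $v$ for which $a=\lvert A_v\rvert$ satisfies
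\begin{equation}\label{eq:v}
a\geq d(v)/4\qquad\text{and}\qquad a^2\geq16(b_v+kn).
\end{equation}

Write $c_Y(x,z)=\min\{k,\lvert N(x)\cap N(z)\cap Y\rvert\}$. Choose $X,Y\subseteq B_v$, not necessarily disjoint, to maximize
$$\Phi(X,Y)=\sum_{(x,z)\in X\times X}\Big(c_Y(x,z)-\frac{3k}4\Big)-k^2\lvert Y\rvert,$$
and let $W=X\cup Y$. Each of the three properties follows from one comparison. First, by~\eqref{eq:v},
$$\frac{k\lvert X\rvert^2}4\geq\Phi(X,Y)\geq\Phi(A_v,B_v)\geq\frac{ka^2}4-kb_v-k^2n\geq\frac{3ka^2}{16}.$$
Thus $\lvert X\rvert\geq a/2\geq\max\{k,d(v)/8\}$. As $W\subseteq B_v$, this gives~\ref{w:deg}.

Second, deleting a vertex $y$ from $Y$ raises $\Phi$ by at least $k^2-\lvert N(y)\cap X\rvert^2$. This cannot be positive, which gives~\ref{w:in}.

Third, deleting a vertex $x$ from $X$ does not raise $\Phi$, so
$$2\sum_{z\in X}\Big(c_Y(x,z)-\frac{3k}4\Big)\geq c_Y(x,x)-\frac{3k}4\geq-\frac{3k}4.$$
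As $\lvert X\rvert$ is large, we get $\sum_{z\in X}c_Y(x,z)\geq0.7k\lvert X\rvert$. For $x,x'\in X$, it follows that
$$\sum_{z\in X}\min\{c_Y(x,z),c_Y(x',z)\}\geq\sum_{z\in X}\big(c_Y(x,z)+c_Y(x',z)-k\big)\geq\frac{2k\lvert X\rvert}5.$$
On the left, the terms below $k/5$ contribute at most $k\lvert X\rvert/5$, and no term exceeds $k$. So at least $\lvert X\rvert/5\geq k/5$ terms are at least $k/5$, which gives~\ref{w:close}.
\end{proof}

\subsection{The reservoir}

Fix $X$ and $W$ as in Lemma~\ref{lem:set}.

\begin{lemma}\label{lem:reservoir}
There are a partition $W=W_1\cup W_2\cup W_3$ and a $K_{201,201}$-free subgraph $R$ of $G$ with vertex set $W$ such that the following holds. Let $w,w'\in W$ be distinct, let $i\in\{1,2,3\}$, let $Q$ be a set of at most $11h$ vertices, and let $T\subseteq R$ have maximum degree at most $3h$. Then $R-E(T)$ contains a path from $w$ to $w'$ with between three and five internal vertices, all in $W_i\setminus Q$.
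\end{lemma}

\begin{proof}
Put each vertex of $W$ into a uniformly random class $W_i$, and put each edge of $G[W]$ into $R$ with probability $q=n^{-0.01}$, all independently. The expected number of copies of $K_{201,201}$ in $R$ is at most $n^{402}q^{201^2}=o(1)$. For each $i$, consider the numbers of
\begin{enumerate}[label=\upshape(\alph*),nosep]
\item\label{r:a} $R$-neighbors in $X\cap W_i$ of a given vertex of $W\setminus X$,
\item\label{r:b} vertices of $X\cap W_i$ close to two given vertices of $X$, and
\item\label{r:c} common $R$-neighbors in $W_i$ of two given distinct close vertices.
\end{enumerate}
These are $O(n^2)$ binomial variables, and by Lemma~\ref{lem:set} each has mean at least $kq^2/15\geq n^{0.97}/15$. By~\eqref{eq:hoeffding}, we can fix an outcome in which they all exceed $20h$ and $R$ is $K_{201,201}$-free.

We build the path greedily. If $w\in X$, let $x=w$. Otherwise, use~\ref{r:a} to choose an $R$-neighbor $x\in X\cap W_i$ of $w$. Obtain $x'$ from $w'$ in the same way. By~\ref{r:b}, choose $z\in X\cap W_i$ close to $x$ and $x'$. By~\ref{r:c}, choose $y,y'\in W_i$ such that $x\,y\,z\,y'x'$ is a path in $R$. At each choice, we exclude $Q$, the vertices $w,w'$, the vertices already chosen, and the at most $6h$ vertices which would put an edge of $T$ on the path. This excludes at most $17h+6<20h$ vertices, so every choice can be made.
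\end{proof}

\subsection{Closing linear forests into cycles}

Fix $W_1,W_2,W_3$ and $R$ as in Lemma~\ref{lem:reservoir}. For $U\subseteq W$, a linear forest in $G-E(R)$ is \emph{$U$-closable} if the ends of all its paths lie in $W$ and, for some $i$, it has no vertex in $U\cap W_i$.

\begin{lemma}\label{lem:closing}
Let $U\subseteq W$ with $\lvert W\setminus U\rvert\leq h$. Suppose that we are given $s$ edge-disjoint $U$-closable linear forests, and that each vertex is an end of at most $2D$ of their paths. Then there are at most $s+h$ edge-disjoint cycles which cover all edges of these forests and whose other edges lie in $R$.
\end{lemma}

\begin{proof}
The forests have at most $nD\leq h^2$ paths in total. By dividing each forest with $r$ paths into $\lceil r/h\rceil$ forests, we obtain at most $s+h$ nonempty $U$-closable forests with at most $h$ paths each.

We treat these in turn. Suppose that the current forest avoids $U\cap W_i$, and orient its paths $P_1,\dots,P_r$ arbitrarily. For $j=1,\dots,r$, we use Lemma~\ref{lem:reservoir} to join the last vertex of $P_j$ to the first vertex of $P_{j+1}$, where $P_{r+1}=P_1$, by a path which we call a \emph{link}. For $T$ we take the union of all earlier links. For $Q$ we take the union of
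\begin{itemize}[nosep]
\item the set $W\setminus U$,
\item the set of internal vertices of the earlier links of the current forest, and
\item the set of vertices which are internal to $h$ earlier links.
\end{itemize}
There are at most $h$ links for each forest and at most $h^2$ in all, so $\lvert Q\rvert\leq h+5h+5h$. No vertex ever becomes internal to more than $h$ links or an end of more than $2D$ links, so $T$ has maximum degree at most $2h+2D\leq3h$. Thus Lemma~\ref{lem:reservoir} always applies.

All links are edge-disjoint. The links of the current forest have disjoint interiors inside $U\cap W_i$, which the forest avoids. Hence they form a single cycle together with the forest.
\end{proof}

\section{Contracting the set}\label{sec:dense}

We now prove Theorem~\ref{thm:dense}, keeping the notation of Section~\ref{sec:set}. Let $m=\lvert W\rvert\geq n^{0.99}$.

\medskip\noindent\textbf{Long paths.}
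Let $H$ consist of the edges of $G-E(R)$ with at least one end in $W$. A vertex outside $W$ has degree at most $m$ in $H$, so $H$ has maximum degree at most $8m$ by~\ref{w:deg}. An edge meets at most two of the sets $W_i$, so we can split $H$ into graphs $H_1,H_2,H_3$ such that no edge of $H_i$ meets $W_i$. Apply Lemma~\ref{lem:forests} to each of them. We get at most $3(4m+n^{0.76})\leq13m$ edge-disjoint linear forests, each avoiding some $W_i$. They have $M=O(n^{1.76})$ paths in total and miss $O(n^{1.76})$ edges of $H$.

We trim these paths one after another, to move their ends into $W$ and to spread the ends out. At any moment, call a vertex of $W$ \emph{full} if it is an end of $D$ paths which have already been trimmed, and \emph{free} otherwise. If the next path has at least two free vertices, we keep its subpath from the first free vertex to the last. If not, we drop the path.

In either case, at most two of the edges lost from this path have a free end. Every other lost edge has a full end, because every edge of $H$ meets $W$. At most $2M/D$ vertices ever become full, so at most $2M+2Mn/D=O(n^{1.84})$ edges are lost in total. Let $\mathcal{F}_1$ be the family of trimmed forests. Each vertex is an end of at most $D$ of their paths.

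Let $G_1$ arise from $G$ by deleting the edges of $R$ and of the forests in $\mathcal{F}_1$, and put
$$U=\{w\in W:d_{G_1}(w)\leq D\}.$$
Only $O(n^{1.84})$ edges of $G_1$ meet $W$, so $\lvert W\setminus U\rvert=O(n^{1.84}/D)=O(n^{0.92})$, which is less than $h$. The forests in $\mathcal{F}_1$ are $U$-closable.

\medskip\noindent\textbf{Short paths.}
At each vertex $v\notin U$, arrange the edges of $G_1$ from $v$ to $U$ into pairs, with at most one edge left over. A \emph{short path} is a path of length two formed by such a pair, or an edge of $G_1[U]$. Each short path meets $U$ exactly in its two ends, so we can assign to it an index $i$ such that it avoids $U\cap W_i$.

A vertex of $U$ lies on at most $D$ short paths, and any other vertex lies on at most $m/2$. So each short path shares a vertex with fewer than $2D+m/2\leq m$ others. By greedy coloring, the short paths with a given index can be divided into $m$ classes of vertex-disjoint paths. This yields a family $\mathcal{F}_2$ of at most $3m$ linear forests, all of them $U$-closable.

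\medskip\noindent\textbf{Contraction.}
Let $G_2$ arise from $G_1$ by deleting the edges of the short paths. In $G_2$, the set $U$ is independent, and every other vertex has at most one neighbor in $U$. So identifying all vertices of $U$ gives a simple graph $G'$ whose edges correspond bijectively to those of $G_2$, and
\begin{equation}\label{eq:gain}
n-\lvert G'\rvert=\lvert U\rvert-1\geq m-h-1\geq m/2.
\end{equation}

Partition $E(G')$ into $f(G')$ cycles and single edges, and view the parts in $G_2$. A cycle of $G'$ visits the new vertex at most once. So each part is a single edge, a cycle, or a path which meets $U$ exactly in its two ends. Let $\mathcal{F}_3$ be the family of parts of the last kind. Each of them has only two vertices in $U$, so on its own it is a $U$-closable linear forest.

\medskip\noindent\textbf{Closing up.}
The forests in $\mathcal{F}_1\cup\mathcal{F}_2\cup\mathcal{F}_3$ are edge-disjoint. The paths from $\mathcal{F}_2\cup\mathcal{F}_3$ lie in $G_1$ and end in $U$, so by the definition of $U$, each vertex is an end of at most $D$ of them. Counting $\mathcal{F}_1$ as well, each vertex is an end of at most $2D$ paths. Hence Lemma~\ref{lem:closing} covers all three families, together with some edges of $R$, by at most $16m+\lvert\mathcal{F}_3\rvert+h$ edge-disjoint cycles.

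The edges of $G$ outside these cycles are those of the other $f(G')-\lvert\mathcal{F}_3\rvert$ parts of $G_2$, which are already cycles and single edges, and the unused edges of $R$. The latter form a $K_{201,201}$-free graph on $m$ vertices, so they need at most $C_0m$ parts by Corollary~\ref{cor:free}. As $h\leq m$, we conclude from~\eqref{eq:gain} that
$$f(G)\leq f(G')+(17+C_0)m\leq f(G')+(34+2C_0)\big(n-\lvert G'\rvert\big).$$
So Theorem~\ref{thm:dense} holds with $K=34+2C_0$.\qed

\section{Concluding remarks}

The exponents above were chosen to make the estimates easy to check. The induction works with any threshold $n^{2-\varepsilon}$ in place of $n^{1.996}$, and this is why greedy routing along paths of bounded length is enough in the dense case. The price is an enormous constant in Theorem~\ref{thm:eg}, far from the lower bound $3/2$ given by complete bipartite graphs (see~\cite[Section~6]{bm}). In particular, the argument does not come near the bound $\lfloor(n-1)/2\rfloor$ which Haj\'os conjectured for graphs with all degrees even (see~\cite{lovasz}).

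\section*{Use of AI tools}
The proof and the text of this paper were produced by Claude (Anthropic).

\end{document}
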